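\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\E{\mathbb E}
\def\P{\mathbb P}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\G{\mathcal G}
\def\one{\mathbf 1}
\def\d{\mathrm d}
\def\Re{\operatorname{Re}}
\def\Ent{\operatorname{Ent}}
\def\dist{\operatorname{dist}}

\begin{document}
\title{Extreme gaps in the two-dimensional Coulomb gas}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove Poisson limit theorems for the largest and smallest bulk gaps of the two-dimensional Coulomb gas, for a general potential and every inverse temperature $0<\beta\le 2$. The maximum gap has Gumbel fluctuations. After unfolding, the normalizations do not depend on the potential.
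\end{abstract}
\maketitle

\section{Introduction}

The eigenvalues of a random matrix repel each other, so their extreme spacings lie outside the scope of classical extreme value theory. For one-dimensional spectra a good deal is known. Ben Arous and Bourgade \cite{BB} found the law of the smallest gaps and the size of the largest gaps of the CUE and GUE, and Feng and Wei \cite{FW} found the fluctuations of the largest gaps. These results extend to Wigner matrices \cite{Bou,LLM}, and those on the largest gaps extend to unitary-invariant ensembles \cite{Ch26}.

In two dimensions, the basic model is the Coulomb gas, or one-component plasma. It consists of $n$ particles in a confining potential, with logarithmic repulsion at inverse temperature $\beta$. When $\beta=2$ the gas is determinantal, and for the quadratic potential it is the spectrum of a complex Ginibre matrix. Lopatto and Otto \cite{LO} showed that the largest bulk gap of this matrix is asymptotic to $(4\log n)^{1/4}$ in microscopic units, and Moreillon \cite{Mor} then showed that its fluctuations are Gumbel. The smallest gaps at $\beta=2$ have a Poisson limit, by work of Shi and Jiang \cite{SJ} for the quadratic potential and of Charlier \cite{Ch25} for general potentials. All of these proofs use the determinantal structure.

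In this paper, we find the limiting laws of both the largest and the smallest bulk gaps for every $\beta\in(0,2]$ and a general potential. At each extreme the gaps form a Poisson process, and the maximum gap is asymptotically Gumbel. The laws are universal in a strong sense. Once gaps are measured in units of the local spacing, the extreme ones are located according to the equilibrium measure, and their centering and scaling are deterministic and independent of the potential. We are not aware of a Poisson limit theorem in the literature for either extreme at any fixed $\beta\neq2$. For the largest gaps, the result also appears to be new at $\beta=2$ when the potential is not quadratic. We do not treat $\beta>2$; see Remark~\ref{r:scope}.

\subsection{Proof ideas}
An extreme gap occurs in a given microscopic cell with probability of order $1/n$. We need this probability up to a factor $1+o(1)$, on average over nearby cells, and we need approximate independence between cells. There is no formula for the former, and we use no pointwise decay of correlations for the latter. Instead, we study the conditional probability $\lambda_u$ of an extreme gap in the cell $u$, given the particles outside a disk of radius $\log n$ around it. The argument has three steps.

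First, we show that $\lambda_u\le n^{-1+o(1)}$ with overwhelming probability. Resampling one particle and applying the maximum principle controls the electric potential up to $O(\log\log n)$, even after conditioning on a hole. A Ward identity then gives the logarithmic derivative of the hole probability in the radius.

Second, we show that sums of the $\lambda_u$ concentrate. For $\beta\le2$ the kernel $|x-y|^\beta$ is conditionally negative definite. As a consequence, symmetric functions of the gas satisfy the same entropy inequality as functions of independent particles. Since $\lambda_u$ is nearly a local function of the configuration, sub-Gaussian bounds follow, and the Chen--Stein method gives a Poisson approximation.

Third, we identify the intensity. Two independent gases, with different potentials and particle numbers, can exchange their configurations in a disk of radius $\ell$ at a cost of $\exp(\ell^{3/2+o(1)})$ in probability. Concentration in this disk holds at speed $\ell^{2-o(1)}$. Hence the sum of the $\lambda_u$ over the disk must have nearly the same mean in the two gases.

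\subsection{Related works}
For general $\beta$, Thoma \cite{Tho} found the order of the smallest gaps and proved tightness. Other separation estimates appear in \cite{Am18,AR}. Local laws and large deviation principles were proved in \cite{BBNY,LS,AS}, and the maximum of the potential was studied in \cite{LLZ}. The exponent $\beta r^4/8$ for the probability of a hole goes back to Jancovici, Lebowitz, and Manificat \cite{JLM}. Precise expansions at $\beta=2$ are given in \cite{Ch24,Mor}.

Several of our tools have earlier sources. Lemma~\ref{l:conc} is a continuum version of results on strongly log-concave distributions \cite{ALOV,BH,CGM}. That class is known to contain the powers, with exponent at most one, of discrete determinantal measures of fixed cardinality. Our proof follows the trickle-down argument of Oppenheim \cite{Opp} and the entropy argument of Cryan, Guo, and Mousa \cite{CGM}. One-particle resampling combined with subharmonicity is used in \cite{Am18,Am21,Tho}, and Ward identities are used in \cite{AHM,BBNY}. Swapping parts of two independent samples is a familiar device; see for instance \cite{She}. Here it replaces the screening constructions of \cite{LS,AS}, and we implement it with the pipage rounding of \cite{AgS}. We prove every estimate on the gas that we need.

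\section{Model and main results}

Fix $\beta\in(0,2]$ and a $C^3$ function $Q\colon\C\to\R$ with $\liminf_{|z|\to\infty}Q(z)/\log|z|^2>1$. For large $n$, the Coulomb gas is the random vector $(z_1,\dots,z_n)\in\C^n$ with density proportional to
\[
\prod_{i<j}|z_i-z_j|^\beta\prod_{i=1}^n e^{-\beta nQ(z_i)/2}.
\]
We recall the following facts from \cite{ST,HM}. The equilibrium measure $\mu$ is a probability measure with compact support $S$ and density $\rho=(4\pi)^{-1}\Delta Q\,\one_S$. For a suitable constant $c_Q$, the function
\[
\zeta_0(z)=\tfrac12Q(z)-\int\log|z-w|\,\mu(\d w)-c_Q
\]
is nonnegative on $\C$ and vanishes on $S$. If $Q(z)=|z|^2$, then $\mu$ is uniform on the unit disk.

The \emph{bulk} is the set of interior points of $S$ at which $\rho>0$. Throughout, $B$ is a nonempty open set whose closure lies in the bulk, and such that the $\epsilon$-neighborhood of $\partial B$ has area $O(\epsilon)$. We define the nearest-neighbor gaps and their unfolded versions by
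\[
d_i=\min_{j\ne i}|z_i-z_j|,\qquad g_i=\sqrt{\pi n\rho(z_i)}\,d_i .
\]
Our centering is expressed through the spacing distribution of a single reference model. Set
\[
q_{\beta,n}(r)=\frac4n\,\E\,\#\{i:|z_i|<1/2,\ g_i>r\}\qquad\text{for }Q(z)=|z|^2 .
\]

\begin{theorem}\label{t:large}
Let $0<\beta\le2$.
\begin{itemize}
\item[(a)] For every $r\ge0$, the limit $q_\beta(r)=\lim_{n\to\infty} q_{\beta,n}(r)$ exists and is positive. As $r\to\infty$, uniformly for $|r'-r|\le1$,
\begin{equation}\label{e:q}
\log q_\beta(r)=-\frac\beta8r^4+O(r^3),\qquad
\log\frac{q_\beta(r')}{q_\beta(r)}=-\frac\beta8(r'^4-r^4)+O\big(r^2|r'-r|+r^{-4}\big).
\end{equation}
In particular, $r_n:=\inf\{r\ge 0:nq_\beta(r)\le1\}$ satisfies $r_n=(8\beta^{-1}\log n)^{1/4}+O(1)$.
\item[(b)] For all $Q$ and $B$ as above, the point process
\[
\sum_{i:\,z_i\in B}\delta_{\left(z_i,\ \frac\beta8(g_i^4-r_n^4)\right)}
\]
on $\C\times(-\infty,\infty]$ converges in distribution to the Poisson process with intensity $\one_B(z)\mu(\d z)\,e^{-t}\d t$.
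\end{itemize}
\end{theorem}

Without unfolding, the largest gaps are governed by the smallest value of the density. Set $\rho_*=\min_{\overline B}\rho$ and
\[
\bar r_n=\inf\Big\{r\ge0:\ n\int_Bq_\beta\big(r\sqrt{\pi\rho(z)}\big)\,\mu(\d z)\le1\Big\}.
\]

\begin{corollary}\label{c:max}
Let $0<\beta\le 2$, and let $M_{n,k}$ be the $k$-th largest of the $d_i$ with $z_i\in B$. For all $k\ge1$ and $t\in\R$,
\[
\lim_{n\to\infty}\P\Big(\frac{\beta(\pi\rho_*)^2}{8}\big(n^2M_{n,k}^4-\bar r_n^4\big)\le t\Big)=e^{-e^{-t}}\sum_{j=0}^{k-1}\frac{e^{-jt}}{j!}.
\]
Moreover, $\bar r_n^4\sim 8\log n/(\beta\pi^2\rho_*^2)$.
\end{corollary}

Our last result concerns the other extreme.

\begin{theorem}\label{t:small}
Let $0<\beta\le2$. There exists $c_\beta\in(0,\infty)$, depending only on $\beta$, such that for all $Q$ and $B$ as above, the point process
\[
\sum_{i,j:\ z_i\in B,\ \Re z_i<\Re z_j}\delta_{\left(z_i,\ n^{1/(2+\beta)}\sqrt{\pi n\rho(z_i)}\,|z_i-z_j|\right)}
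\]
on $\C\times[0,\infty)$ converges in distribution to the Poisson process with intensity $\one_B(z)\mu(\d z)\,c_\beta(2+\beta)t^{1+\beta}\d t$. Moreover, for all $t>0$,
\begin{equation}\label{e:min}
\lim_{n\to\infty}\P\Big(n^{\frac12+\frac1{2+\beta}}\min_{z_i\in B}d_i>t\Big)=\exp\Big(-c_\beta t^{2+\beta}\int_B(\pi\rho)^{1+\beta/2}\,\d\mu\Big).
\end{equation}
\end{theorem}

\begin{remark}\label{r:scope}
At $\beta=2$, the Ginibre kernel gives $c_2=1/4$ and $q_2(r)=\prod_{k\ge2}\Gamma(k,r^2)/\Gamma(k)$. The expansion of $\log q_2$ up to $o(1)$ in \cite{Mor} then makes the centering in Theorem~\ref{t:large} explicit. For $\beta<2$ we have no closed form for $q_\beta$ or $c_\beta$. The assumption $\beta\le 2$ is used in an essential way only in Lemma~\ref{l:conc}.
\end{remark}

\section{Preliminaries}

We write $B_t(x)$ for the open disk of radius $t$ around $x$, and $B_t=B_t(0)$. The area of a set $E$ is $|E|$, and finite sets are identified with their counting measures. We fix a smooth radial probability density $b$ supported in $B_1$.

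We always take $n$ large. Constants $C,c>0$ may depend on $\beta$, $Q$, $B$, and on the fixed parameters $A$ and $K$ introduced below. An event holds \emph{with overwhelming probability} if, for every $A$, its probability is at least $1-n^{-A}$ for all $n\ge n_0(A)$. We set
\[
L=\log n,\qquad s=\log L.
\]
Everything up to and including Lemma~\ref{l:localize} holds, with the same proofs, for any $L\in[\frac12\log n,\log n]$. We use this when comparing two values of $n$.

\subsection{Microscopic coordinates}
Fix a compact neighborhood $B_*$ of $\overline B$ inside the bulk. For $z_0\in B_*$, the \emph{gas centered at $z_0$} is the image $X=\{x_1,\dots,x_n\}$ of $\{z_1,\dots,z_n\}$ under the map
\[
z\mapsto x=\sqrt{\pi n\rho(z_0)}\,(z-z_0).
\]
All estimates are uniform in $z_0$. Let $m(x)\,\d x$ be the image of $n\mu$, and set
\[
a=\pi m,\qquad h=\log|\cdot|*m,\qquad \zeta(x)=n\zeta_0(z).
\]
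The density of $(x_1,\dots,x_n)$ is proportional to $\prod_{i<j}|x_i-x_j|^\beta\prod_ie^{-\beta(h+\zeta)(x_i)}$. We have $m\le C$, $a(0)=1$, and $|\nabla h|\le C\sqrt n$. Further, $\Delta(h+\zeta)\le C$ within distance $1$ of the support of $m$.

A \emph{bulk point} is a point within distance $n^{1/4}$ of the image of $B_*$. Within distance $n^{1/4}$ of any bulk point,
\begin{equation}\label{e:bulk}
\zeta=0,\qquad c\le a\le C,\qquad|\nabla a|\le Cn^{-1/2}.
\end{equation}
For $x\in X$, let $d(x)=\dist(x,X\setminus\{x\})$, so that $g_i=\sqrt{a(x_i)}\,d(x_i)$. The potential and its regular part are
\[
U(x)=\sum_{y\in X}\log|x-y|-h(x),\qquad U^\circ(x)=\sum_{y\in X\setminus\{x\}}\log|x-y|-h(x).
\]
For every $f\in C_c^2(\C)$,
\begin{equation}\label{e:green}
\sum_{x\in X}f(x)-\int fm=\frac1{2\pi}\int U\Delta f .
\end{equation}
We will often use the following consequence of the sub-mean value property and Jensen's inequality. If $V+C|\cdot-x|^2$ is subharmonic in $B_1(x)$, then
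\begin{equation}\label{e:submean}
e^{\beta V(x)}\le C'\int_{B_1(x)}e^{\beta V}.
\end{equation}

\subsection{Concentration}

\begin{lemma}\label{l:conc}
Let $F$ be a bounded measurable function of finite subsets of $\C$. Suppose that every $n$-point set $Y$ satisfies
\[
\max_{y\in Y}|F(Y)-F(Y\setminus\{y\})|\le\delta,\qquad\sum_{y\in Y}\big(F(Y)-F(Y\setminus\{y\})\big)^2\le v .
\]
Then $\P(|F(X)-\E F(X)|\ge t)\le2e^{-t^2/(4v)}$ for $0\le t\le 2v/\delta$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $k\ge2$. Suppose that $(y_1,\dots,y_k)$ has a probability density proportional to $\prod_{i<j}|y_i-y_j|^\beta\prod_iw(y_i)$, for some $w\ge0$. We claim that for all bounded real $f$,
\begin{equation}\label{e:neg}
\E[f(y_1)f(y_2)]\le(\E f(y_1))^2 .
\end{equation}
Suppose first that $k=2$. Normalizability implies $\int(1+|y|^\beta)w(y)\,\d y<\infty$. Since $\beta\le2$, the kernel $|x-y|^\beta$ is conditionally negative definite \cite{Sch}. So the form $(f,f')\mapsto\E[f(y_1)f'(y_2)]$ is negative semidefinite on the hyperplane $\{\int fw=0\}$, and it cannot be positive definite on a two-dimensional space. Its Gram determinant at the pair $1,f$ is therefore nonpositive, which is \eqref{e:neg}.

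For $k\ge3$, consider the self-adjoint contraction $Tf(y)=\E[f(y_2)\mid y_1=y]$ on $L^2$ of the law of $y_1$. Given $y_k$, the other points have a law of the same form. By induction,
\[
\langle f,Tf\rangle=\E\big[\E[f(y_1)f(y_2)\mid y_k]\big]\le\E[(Tf(y_k))^2]=\langle f,T^2f\rangle .
\]
Hence the spectrum of $T$ does not meet $(0,1)$. If $Tf=f$, then $f(y_1)=f(y_2)$ almost surely. Since the law of $(y_1,y_2)$ is equivalent to $w\otimes w$, this forces $f$ to be constant. Thus $T\le0$ on functions of mean zero, which proves \eqref{e:neg}.

\emph{Step 2.} Let $f$ be a symmetric function of $(x_1,\dots,x_n)$, bounded above and away from zero, with $\E f=1$. Let $\nu=f\,\P$. Write $H_j$ for the relative entropy of the law of $(x_1,\dots,x_j)$ under $\nu$ with respect to its law under $\P$.

Fix $0\le j\le n-2$ and condition both measures on $x_1,\dots,x_j$. Let $\gamma$ be the density of the conditional law of $x_{j+1}$ under $\nu$ with respect to that under $\P$. By the variational formula for entropy, the relative entropy of the conditional laws of $(x_{j+1},x_{j+2})$ is at least
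\[
\E_\nu\log\big(\gamma(x_{j+1})\gamma(x_{j+2})\big)-\log\E\big[\gamma(x_{j+1})\gamma(x_{j+2})\big]\ge2\,\E_\nu\log\gamma(x_{j+1}).
\]
Here all expectations are conditional, and we used symmetry and \eqref{e:neg}. Averaging and applying the chain rule gives $H_{j+2}-H_j\ge2(H_{j+1}-H_j)$. So $j\mapsto H_j$ is convex. Since $H_0=0$, we get $H_n\le n(H_n-H_{n-1})$. By symmetry, this says that
\begin{equation}\label{e:tensor}
\Ent f\le\sum_{i=1}^n\E[\Ent_if],
\end{equation}
where $\Ent f=\E[f\log f]-\E f\log\E f$, and $\Ent_i$ is the same functional conditional on $(x_j)_{j\ne i}$. By homogeneity, the normalization $\E f=1$ can be dropped.

\emph{Step 3.} We conclude by Herbst's argument, as in \cite[Chapter 6]{BLM}. Let $F_i=F(X\setminus\{x_i\})$. The inequality $\Ent f\le\E[f\log(f/c)-f+c]$ holds for every $c>0$. We apply it conditionally, with $c=e^{\lambda F_i}$. For $|\lambda|\delta\le1$, \eqref{e:tensor} gives
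\[
\Ent e^{\lambda F}\le\sum_i\E\Big[e^{\lambda F}\big(e^{-\lambda(F-F_i)}-1+\lambda(F-F_i)\big)\Big]\le\lambda^2v\,\E e^{\lambda F}.
\]
Thus the derivative of $\lambda^{-1}\log\E e^{\lambda F}$ is at most $v$, and so $\log\E e^{\lambda(F-\E F)}\le\lambda^2v$. Markov's inequality with $\lambda=\pm t/(2v)$ finishes the proof.
\end{proof}

\subsection{A global bound on the potential}

\begin{lemma}\label{l:global}
Each $x_i$ has density at most $C$. Further, for every $A>0$ there exists $C$ such that the following event $\G_A$ has probability at least $1-n^{-A}$. All $x\in X$ satisfy $d(x)\ge n^{-C}$ and $|U^\circ(x)|\le CL$, and
\[
-CL+\min\{0,\log\dist(x,X)\}\le U(x)\le CL\qquad\text{for all }x\in\C.
\]
\end{lemma}

\begin{proof}
Let $U_i=U-\log|\cdot-x_i|$ and $M_i=\sup U_i$. The function $U_i$ is subharmonic off the support of $m$ and tends to $-\infty$ at infinity. So $M_i$ is attained on this support, where $\zeta=0$. Given the other particles, $x_i$ has density proportional to $e^{\beta(U_i-\zeta)}$. By \eqref{e:submean} at the maximizer, this density is at most
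\[
Ce^{\beta(U_i-M_i)}e^{-\beta\zeta}\le C.
\]
The growth condition on $Q$ gives $\int(1+|x|)e^{-\beta\zeta(x)}\d x\le n^C$. Hence, with probability at least $1-n^{-A}$, all $i$ satisfy
\[
|x_i|\le n^C,\qquad d(x_i)\ge n^{-C},\qquad U_i(x_i)\ge M_i-CL .
\]
We work on this event. Let $\delta=n^{-C'}$, with $C'$ so large that $U_i=U_i(x_i)+O(1)$ on $\overline{B_\delta(x_i)}$.

Since $m$ has mass $n$, the function $U$ is harmonic at $\infty$, with value $0$ there. So $M=\sup U$ is nonnegative and is attained on the support of $m$. It follows that $M\le M_i+CL$ for all $i$, and therefore $U\ge M-CL$ on each circle $\partial B_\delta(x_i)$. Now $U$ is superharmonic on the complement of these disks in the Riemann sphere, so $U\ge M-CL$ on the whole complement. Evaluating at $\infty$ gives $M\le CL$. Thus $|U|\le CL$ outside the disks. The remaining claims follow from the identity $U=U^\circ(x_i)+\log|\cdot-x_i|+O(1)$ on $\overline{B_\delta(x_i)}$.
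\end{proof}

On $\G_A$, we have
\begin{equation}\label{e:L1}
\int_E|U|\le CL|E|\qquad\text{for all Borel sets $E$ with }|E|\ge1/n .
\end{equation}
Applying \eqref{e:green} to bump functions, we find that on $\G_A$, every disk of radius $t\ge1$ on which \eqref{e:bulk} holds satisfies
\begin{equation}\label{e:count}
ct^2-CL\le X(B_t(x))\le C(t^2+L).
\end{equation}

\subsection{Conditional Palm measures}\label{s:palm}
Let $R\in\{L,10L\}$. For a bulk point $u\in\mathbb Z^2$, set $T_u=u+[0,1)^2$ and $D_u=B_R(u)$. The exterior configuration $\omega=X\setminus D_u$ determines $N=X(D_u)$. Given $\omega$, the particles in $D_u$, taken in random order, have density on $D_u^N$ proportional to
\begin{equation}\label{e:cond}
\prod_{i<j}|y_i-y_j|^\beta\prod_{i=1}^Ne^{\beta W(y_i)},\qquad W(y)=\sum_{x\in\omega}\log|y-x|-h(y).
\end{equation}
By \eqref{e:submean},
\begin{equation}\label{e:wegner}
\text{given $\omega$ and $(y_j)_{j\ne i}$, the density of $y_i$ is at most $C$ on $B_{R-1}(u)$.}
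\end{equation}
In particular, the conditional intensity $I_u(x)$ of $X$ given $\omega$ is at most $CN$ for $x\in T_u$. Let $\P^x$ be the law of $X$ given $\omega$ and $y_N=x$. Then for all measurable $f\ge0$,
\begin{equation}\label{e:campbell}
\E\Big[\sum_{x\in X\cap T_u}f(x,X)\,\Big|\,\omega\Big]=\int_{T_u}I_u(x)\,\E^x[f(x,X)]\,\d x .
\end{equation}
We define
\[
p_x(r)=\P^x(d(x)>r),\qquad\P^{x,r}=\P^x(\,\cdot\mid d(x)>r).
\]
We call the pair $(x,\omega)$ \emph{$A$-regular} if $\P^x(\G_A^c)\le n^{-A/2}$. In that case $N\le CL^2$, by \eqref{e:count}. Markov's inequality and \eqref{e:campbell} give
\begin{equation}\label{e:irregular}
\E\int_{T_u}I_u(x)\one\{(x,\omega)\text{ is not $A$-regular}\}\,\d x\le n^{1-A/2}.
\end{equation}

\section{Auxiliary statements}

We begin by improving Lemma~\ref{l:global} near a hole. For $x\in T_u$, let $\phi_r$ be the continuous function that solves $\Delta\phi_r=-2\pi m$ in $B_r(x)$ and vanishes outside this disk. It is $Cr$-Lipschitz. Its distributional Laplacian is $-2\pi m\one_{B_r(x)}$ plus a positive measure on $\partial B_r(x)$. By \eqref{e:bulk} and the comparison principle,
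\begin{equation}\label{e:phi}
\phi_r(y)=\big(1+O(rn^{-1/2})\big)\frac{a(x)}2\big(r^2-|y-x|^2\big)_+ .
\end{equation}

\begin{lemma}\label{l:local}
Fix $A,K>0$. Let $(x,\omega)$ be $A$-regular, and let $L^{-2}\le r\le KL^{1/4}$. Outside an event of $\P^{x,r}$-probability at most $L^{-10}+\P^{x,r}(\G_A^c)$, there exists $M\in\R$ such that
\begin{equation}\label{e:local}
\int_{B_1(y)}|U-\phi_r-M|\le Cs\qquad\text{for all }y\in B_{R/3}(x).
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $x=0$, and put $\delta=L^{-2}$. The particles $y_1,\dots,y_{N-1}$ lie in $D_u\setminus B_r$. Set
\[
V=U-\log|\cdot|-\phi_r,\qquad V_i=V-\log|\cdot-y_i|.
\]
These functions are harmonic in $B_r$ and superharmonic off $X\setminus\{0\}$. Let $M$ and $M_i$ be their maxima over $\overline{B_{R-3}}$. These maxima are attained outside $B_r$. Since $\phi_r$ is $Cr$-Lipschitz and $\Delta(V_i+\phi_r)\ge-C$,
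\begin{equation}\label{e:almostsub}
V_i(y)\le1+\frac1{|B_t|}\int_{B_t(y)}V_i\qquad\text{for }0<t\le2\delta.
\end{equation}

Given the other particles, $y_i$ has density $Z_i^{-1}|y|^\beta e^{\beta V_i(y)}$ on $D_u\setminus B_r$. Let $y_*\notin B_r$ be a point where $M_i$ is attained. At least half of $B_\delta(y_*)$ lies outside $B_r$, and $V_i\le M_i$ on $B_r$. By \eqref{e:almostsub}, the average of $V_i$ over $B_\delta(y_*)\setminus B_r$ is therefore at least $M_i-2$. Jensen's inequality gives $Z_i\ge L^{-C}e^{\beta M_i}$. Since $N$ and $|D_u|$ are $O(L^2)$, a union bound shows that with probability at least $1-L^{-10}$,
\begin{equation}\label{e:high}
V_i(y_i)\ge M_i-Cs\ge M-C's\qquad\text{for all }i\le N-1 .
\end{equation}
From now on we assume \eqref{e:high} and $\G_A$.

Let $\bar V(y)$ be the average of $M-V$ over $B_\delta(y)$. This function is continuous, and it is subharmonic at distance greater than $\delta$ from $X\setminus\{0\}$. If $y_i\in B_{R-4}$, then \eqref{e:almostsub} and \eqref{e:high} bound the average of $M-V$ over $B_{2\delta}(y_i)$ by $Cs$. Since $M-V\ge0$ on this disk, we get $\bar V\le C_0s$ on $\overline{B_\delta(y_i)}$ for some constant $C_0$. Thus
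\[
w=(\bar V-C_0s)_+
\]
is subharmonic in $B_{R-5}$ and vanishes on these disks. By Lemma~\ref{l:global} and \eqref{e:L1}, we also have $w\le CL$.

By \eqref{e:count}, there is a radius $t=C\sqrt L$ such that every $y\in B_{R-5-3t}$ lies within distance $t$ of some $y_i$ with $i\le N-1$. On the annulus $\delta<|\cdot-y_i|<2t$, we compare $w$ with a multiple of $\log(|\cdot-y_i|/\delta)$. This gives
\[
w(y)\le\frac{\log(t/\delta)}{\log(2t/\delta)}\sup_{B_{3t}(y)}w\le\Big(1-\frac cs\Big)\sup_{B_{3t}(y)}w .
\]
Iterating $\lfloor R/(7t)\rfloor$ times yields $w\le CLe^{-c\sqrt L/s}\le1$ on $B_{R/2}$. Hence, for $y\in B_{R/3}$,
\[
\int_{B_1(y)}|M-V|\le\int_{B_2(y)}\bar V\le Cs.
\]
The term $\log|\cdot|$ contributes a further $O(s)$ to \eqref{e:local}.
\end{proof}

We can now compute the conditional probability of a large gap.

\begin{lemma}\label{l:hole}
Fix $K>0$, and let $A$ be sufficiently large in terms of $K$. Let $(x,\omega)$ be $A$-regular. Then
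\begin{align}
-r\frac{\d}{\d r}\log p_x(r)&=\frac\beta2a(x)^2r^4+O\big((r+s^2)^3\big),&&L^{-2}\le r\le KL^{1/4},\label{e:hazard}\\
-\log p_x(r)&=\frac\beta8a(x)^2r^4+O(r^3+s^7),&&0\le r\le KL^{1/4}.\label{e:hole}
\end{align}
Further, for $L^{-2}\le r\le KL^{1/4}$,
\begin{equation}\label{e:nocluster}
\P^{x,r}\big(\text{some $y\in X\cap B_{R/4}(x)$ with $y\ne x$ has }d(y)>L^{1/5}\big)\le2L^{-10}.
\end{equation}
\end{lemma}

\begin{proof}
Translate so that $x=0$, and write $a$ for the value $a(x)$. We first prove \eqref{e:hazard} under the additional assumption $p_x(r)\ge n^{-A/4}$. This assumption implies $\P^{x,r}(\G_A^c)\le n^{-A/4}$.

Let $\tau=r+s^2$ and $v(y)=y\chi(|y|/\tau)$, where $\chi$ is smooth, equals $1$ on $[0,2]$, and vanishes on $[3,\infty)$. Then $|v|\le C\tau$ and $|\nabla v|\le C$. For small $\epsilon$, the map $y\mapsto y+\epsilon v(y)$ is a diffeomorphism from $D_u\setminus B_r$ onto $D_u\setminus B_{(1+\epsilon)r}$. We make this change of variables in the integral defining $p_x((1+\epsilon)r)$ and differentiate at $\epsilon=0$. The result is
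\begin{equation}\label{e:ward}
r\frac{\d}{\d r}\log p_x(r)=\E^{x,r}\Big[\sum_{i<N}\operatorname{div}v(y_i)+\beta\Re\mathcal T\Big],\qquad
\mathcal T=\sum_{y\in X}v(y)\Big(\sum_{y'\in X\setminus\{y\}}\frac1{y-y'}-2\partial h(y)\Big),
\end{equation}
where $\partial$ is the Wirtinger derivative. Symmetrizing the double sum shows that the quantity inside the expectation is always $O(n^2)$.

Suppose that \eqref{e:local} holds with right side $t$, where $1\le t\le CL$. Set $\mathcal E=2\partial(U*b)$. By \eqref{e:local}, \eqref{e:green}, and the Lipschitz bound on $\phi_r$,
\begin{equation}\label{e:fields}
X(B_{4\tau})\le C(\tau^2+t),\qquad \sup_{y\in B_{4\tau}}\big(X(B_2(y))+|\mathcal E(y)|\big)\le C(r+t),\qquad\sup_{B_{4\tau}\setminus B_{2\tau}}|\mathcal E|\le Ct.
\end{equation}
Let $j$ be the difference between the convolution of $1/y$ with $b*b$ and $1/y$ itself. By Newton's theorem, $j$ is supported in $B_2$. It is odd, and $|j(y)|\le C/|y|$. The expression in parentheses in \eqref{e:ward} equals
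\[
(\mathcal E*b)(y)-\sum_{y'\in X\setminus\{y\}}j(y-y')+(j*m)(y).
\]
The last term is bounded. The middle term contributes $-\frac12\sum_{y\ne y'}(v(y)-v(y'))j(y-y')$ to $\mathcal T$, and each summand here is bounded. In the first term, moving $v$ inside the convolution costs $O(r+t)$ per particle. So \eqref{e:fields} gives
\[
\mathcal T=\int v\,\mathcal E\,(X*b)+O\big((\tau^2+t)(\tau+t)\big).
\]
Since $\bar\partial\mathcal E=\pi(X*b-m*b)$, integration by parts yields
\[
\Re\int v\,\mathcal E\,(X*b)=-\frac1{2\pi}\Re\int\mathcal E^2\,\bar\partial v+\int(m*b)\,v\cdot\nabla(U*b).
\]
The first integral on the right is $O(\tau^2t^2)$, because $\bar\partial v=0$ on $B_{2\tau}$. In the second, \eqref{e:bulk} lets us replace $m*b$ by $a/\pi$ with error $o(1)$. Since $\operatorname{div}v=2$ on $B_{2\tau}$, we obtain from \eqref{e:local} and \eqref{e:phi} that
\[
\frac a\pi\int v\cdot\nabla(U*b)=-\frac a\pi\int(U*b-M)\operatorname{div}v=-\frac{2a}\pi\int\phi_r+O(\tau^2t)=-\frac{a^2r^4}2+O(\tau^2t).
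\]
Altogether, the quantity inside the expectation in \eqref{e:ward} is $-\beta a^2r^4/2+O(\tau^3+\tau^2t^2)$.

On the event of Lemma~\ref{l:local} we take $t=Cs$, and the error is $O(\tau^3)$. The rest of $\G_A$ has probability at most $2L^{-10}$. There \eqref{e:L1} allows us to take $t=CL$, and the error is $O(L^3)$. Finally, $\G_A^c$ contributes $O(n^{2-A/4})$. This proves \eqref{e:hazard} whenever $p_x(r)\ge n^{-A/4}$.

By \eqref{e:wegner}, we have $p_x(L^{-2})\ge1-CNL^{-4}\ge1/2$. Integrating \eqref{e:hazard} gives \eqref{e:hole} for as long as $p_x(r)\ge n^{-A/4}$. But \eqref{e:hole} implies $p_x(r)\ge n^{-C_1K^4-o(1)}$, where $C_1$ does not depend on $A$. If $A$ is large, the continuity of $p_x$ shows that the additional assumption holds on the whole range.

For \eqref{e:nocluster}, suppose that such a particle $y$ exists. Then $|y|>r$. The disk of radius $L^{1/5}/4$ centered at $y+L^{1/5}y/(2|y|)$ contains no particle and does not meet $B_r$. We apply \eqref{e:green} to a bump function on this disk. If \eqref{e:local} held, we would get $cL^{2/5}\le Cs$, which is false for large $n$. So \eqref{e:nocluster} follows from Lemma~\ref{l:local}.
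\end{proof}

We record a consequence. Let $x\mapsto r_x\in[0,KL^{1/4}]$ be deterministic and measurable. Then, with overwhelming probability,
\begin{equation}\label{e:lambdabound}
\E\big[\#\{x\in X\cap T_u:d(x)>r_x\}\mid\omega\big]\le\frac12\exp\Big(L^{4/5}-\frac\beta8\inf_{x\in T_u}a(x)^2r_x^4\Big).
\end{equation}
Indeed, the regular pairs in \eqref{e:campbell} are handled by \eqref{e:hole} and the bound $I_u\le CL^2$. The others are handled by \eqref{e:irregular} and Markov's inequality, with $A$ arbitrarily large.

In the rest of this section we take $R=L$. We set
\[
\ell=n^{1/20},\qquad\Sigma=[0,\lfloor\ell/2\rfloor)^2 .
\]
The next lemma is the counterpart of Lemma~\ref{l:hole} for small gaps.

\begin{lemma}\label{l:pairs}
For $0<\epsilon\le1$,
\begin{equation}\label{e:pairbound}
\E\big[\#\{(x,y)\in X^2:x\in T_u,\ 0<|x-y|\le\epsilon\}\mid\omega\big]\le CN^2\epsilon^{2+\beta}.
\end{equation}
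There is a function $\kappa$, with $0\le\kappa\le CL^4$, such that the two-point correlation function of $X$ satisfies
\begin{equation}\label{e:rho2}
\rho^{(2)}(x,x+y)=|y|^\beta\big(\kappa(x)+O(L^4|y|^{\beta/2})\big),\qquad x\in T_u,\ |y|\le1 .
\end{equation}
The average of $\kappa$ over $[0,t)^2$ is at least $cL^{-4}$ whenever $L^2\le t\le\ell$.
\end{lemma}

\begin{proof}
Translate $x$ to $0$. We use the notation $V_i$ and $Z_i$ from the proof of Lemma~\ref{l:local}, now with $r=0$ and $\phi_r=0$. Under $\P^x$, the other particles have intensity $|y|^\beta\psi_x(y)$ in $D_u$, where
\[
\psi_x(y)=\sum_{i<N}\E^x\big[Z_i^{-1}e^{\beta V_i(y)}\big].
\]
On $B_3$ we can write $Z_i^{-1}e^{\beta V_i}=|\Phi|^\beta e^{-\beta h_0}$. Here $\Phi$ is holomorphic, and $h_0=\log|\cdot|*(m\one_{B_3})$ satisfies $|h_0|+|\nabla h_0|\le C$. The definition of $Z_i$ gives $\int_{B_3\setminus B_2}|\Phi|^\beta\le C$. By subharmonicity, $|\Phi|\le C$ on $\partial B_{5/2}$, and hence $|\Phi|+|\Phi'|\le C$ on $B_2$. Since $\beta/2\le\min\{1,\beta\}$, it follows that
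\[
\psi_x(y)\le CN,\qquad|\psi_x(y)-\psi_x(0)|\le CN|y|^{\beta/2},\qquad|y|\le1.
\]
We also have $I_u\le CN$ and $\E N^2\le CL^4$. So \eqref{e:campbell} gives \eqref{e:pairbound} and \eqref{e:rho2}, with $\kappa(x)=\E[I_u(x)\psi_x(0)]$.

For the lower bound, note that $|B_{L/2}|Z_i^{-1}$ is the conditional expectation of $\one\{|y_i|<L/2\}|y_i|^{-\beta}e^{-\beta V_i(y_i)}$ given the other particles. Further, $V_i(0)-V_i(y_i)=U^\circ(0)-U^\circ(y_i)$. Hence \eqref{e:campbell} yields
\[
\int_{[0,t)^2}\kappa\ge cL^{-4}\,\E\sum_{x,y\in X\cap[0,t)^2,\ 0<|x-y|<L/2}e^{\beta(U^\circ(x)-U^\circ(y))}.
\]
The terms $(x,y)$ and $(y,x)$ add up to at least $2$. By \eqref{e:count}, there are at least $ct^2$ terms on $\G_1$.
\end{proof}

Next we show that conditional expectations given $X\setminus D_u$ are nearly local functions, so that Lemma~\ref{l:conc} applies to their sums.

\begin{lemma}\label{l:localize}
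Let $J\subset\mathbb Z^2$ be a set of bulk points. For $u\in J$, let $f_u$ be a measurable function of $X\cap D_u$ with $0\le f_u\le X(D_u)^2$, and let $\alpha_u$ satisfy $|\alpha_u-a(u)|\le n^{-1/4}$. Set $\lambda_u=\E[f_u\mid X\setminus D_u]$. Suppose that $\theta>0$ is such that $\lambda_u\le\theta/2$ with overwhelming probability, uniformly in $u$.

Then there are functions $F_u$ of $X\cap B_{2L^6}(u)$, with values in $[0,\theta]$ and defined in terms of $u,f_u,\alpha_u,\theta,L,\beta$ alone, with the following properties. With overwhelming probability, $|F_u-\lambda_u|\le\lambda_u/L$. Moreover, $F=\sum_{u\in J}F_u$ satisfies
\begin{equation}\label{e:Fconc}
\P(|F-\E F|\ge t)\le2\exp\Big(-\frac{ct^2}{\theta^2L^{25}\,\#J}\Big)\qquad\text{for all }t\ge0.
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi_u(x)=\chi(|x-u|/L^6)$, where $\chi$ is a fixed smooth function that equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Let $\tilde\lambda_u$ be the expectation of $f_u$ under \eqref{e:cond}, with $N=X(D_u)$ and with $W$ replaced by
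\[
\widetilde W(y)=\sum_{x\in X\setminus D_u}\chi_u(x)\log|y-x|-\frac{\alpha_u}2|y-u|^2 .
\]
We define
\[
F_u=\min\{\tilde\lambda_u,\theta\}\,\one\{X(B_{2L^6}(u))\le L^{13}\}.
\]
This definition makes sense for every finite set $X$.

We work on $\G_A$, where the indicator equals $1$ by \eqref{e:count}. The logarithmic potential $H$ of the signed measure $(1-\chi_u)(X-m)$ is harmonic in $B_{L^6}(u)$. For $|y-u|<L^6/2$, Green's formula and \eqref{e:L1} give
\[
H(y)=-\frac1{2\pi}\int U(x)\big(\Delta\chi_u(x)\log|y-x|+2\nabla\chi_u(x)\cdot\nabla_x\log|y-x|\big)\,\d x=O(Ls).
\]
So the oscillation of $H$ on $D_u$ is $O(sL^{-4})$. By radial symmetry and \eqref{e:bulk}, the potential of $\chi_um$ equals $\frac12\alpha_u|y-u|^2+O(n^{-1/5})$ on $D_u$, up to an additive constant. Hence $W-\widetilde W$ has oscillation $O(sL^{-4})$ on $D_u$. Since $N\le CL^2$, we get $\tilde\lambda_u=(1+O(sL^{-2}))\lambda_u$. As $A$ is arbitrary, the first claim follows.

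Deleting a point $x$ from $X$ changes $F_u$ only if $|x-u|<2L^6$ and $X(B_{2L^6}(u))\le L^{13}+1$. So each point affects at most $CL^{12}$ terms, and each term is affected by at most $L^{13}+1$ points. Lemma~\ref{l:conc} therefore applies with $\delta=C\theta L^{12}$ and $v=C\theta^2L^{25}\#J$. It gives \eqref{e:Fconc} for $t\le\theta\,\#J$. For larger $t$, the left side vanishes.
\end{proof}

We now compare two different gases.

\begin{lemma}\label{l:swap}
Let $n\le n'\le n^2$. Let $X'$ be the gas with $n'$ particles and potential $|z|^2$, centered at a point $z_0'$ with $|z_0'|\le3/4$. If a measurable set $\mathcal A$ of configurations satisfies $\P(X'\cap B_\ell\in\mathcal A)\ge1/2$, then
\[
\P(X\cap B_\ell\in\mathcal A)\ge\exp(-C\ell^{3/2}L^3).
\]
\end{lemma}

\begin{proof}
Take $X$ and $X'$ independent, and use primes for objects associated with $X'$. We call $(X,X')$ \emph{good} if both gases satisfy $\G_1$ and $\dist(X,X')\ge n^{-2}$. By Lemma~\ref{l:global}, this has probability $1-O(1/n)$.

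We encode the pair by the set $Y=X\cup X'$ and a coloring $\sigma$, equal to $1$ on $X$ and to $-1$ on $X'$. Put $V=U-U'$ and $V^\circ=U^\circ-U'^\circ$. Let $\eta\in\{0,1\}^Y$ be supported in $B_{2\ell}$, with $\sum_y\sigma_y\eta_y=0$. Reversing the colors on the support of $\eta$ preserves both particle numbers. Since $\zeta=\zeta'=0$ on $B_{2\ell}$, it multiplies the joint density by $e^{\beta G(\eta)}$, where
\[
G(\eta)=-\sum_{x\in Y}\sigma_x\eta_xV^\circ(x)+\sum_{x,y\in Y,\ x\ne y}\sigma_x\sigma_y\eta_x\eta_y\log|x-y| .
\]
Set $w=\sqrt\ell$. For every good pair, we will construct such an $\eta$ with
\begin{equation}\label{e:eta}
\eta=1\text{ on }B_\ell,\qquad\eta=0\text{ outside }B_{\ell+w},\qquad G(\eta)\ge-C\ell wL^3 .
\end{equation}

\emph{Step 1: a fractional solution.} Let $\chi\colon\C\to[0,1]$ be smooth, equal to $1$ on $B_\ell$, at least $1/2$ on $B_{\ell+w/2}$, and zero outside $B_{\ell+w}$, with $|\nabla\chi|\le C/w$ and $|\Delta\chi|\le C/w^2$. Let $\Omega=\{\ell-1\le|x|\le\ell+w+1\}$.

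For a good pair, we have $Y(\Omega)\le C\ell w$. Within $B_{2\ell}$, each unit disk contains $O(L)$ points of $Y$, the quantities $V^\circ(x)$ and $\log|x-y|$ are $O(L)$ for distinct $x,y\in Y$, and $V*b$ and its gradient are $O(L)$. Also, $|m-m'|\le C\ell n^{-1/2}=C\ell^{-9}$ on $B_{2\ell}$, because $a(0)=a'(0)=1$.

Let $k=\log|\cdot|-\log|\cdot|*b$, which vanishes outside $B_1$. Define
\[
P(x)=\sum_{y\in Y\setminus\{x\}}\sigma_y\chi(y)\log|x-y|,\qquad
H(x)=\sum_{y\in Y}\sigma_y\chi(y)(\log|\cdot|*b)(x-y)-\chi(x)(V*b)(x).
\]
For $x\in Y\cap B_{2\ell}$, we have
\begin{equation}\label{e:P}
\begin{split}
P(x)-\chi(x)V^\circ(x)-H(x)&=\sum_{y\ne x}\sigma_y(\chi(y)-\chi(x))k(x-y)+\chi(x)\big(k*(m-m')\big)(x)\\
&=O\big(\one_\Omega(x)+\ell^{-9}\big).
\end{split}
\end{equation}
The function $H$ is smooth, and
\[
\Delta H(x)=2\pi\sum_{y}\sigma_y(\chi(y)-\chi(x))b(x-y)+\big[2\pi\chi\,((m-m')*b)-2\nabla\chi\cdot\nabla(V*b)-(V*b)\Delta\chi\big](x).
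\]
Thus $|\Delta H|\le CLw^{-1}\one_\Omega+C\ell^{-9}\one_{B_{2\ell}}$. At infinity, $H$ equals a multiple of $\log|x|$ up to $o(1)$, so $H=(2\pi)^{-1}\log|\cdot|*\Delta H$. Using $\int_\Omega|x-y|^{-1}\d y\le C|\Omega|^{1/2}$, we obtain on $B_{2\ell}$ the bounds
\[
|H|\le C\ell L^2,\qquad|\nabla H|\le C\ell^{1/4}L,\qquad|\Delta(\chi H)|\le CL^2\one_\Omega+C\ell^{-9}.
\]
Applying \eqref{e:green} and \eqref{e:L1} to both gases gives $\sum_x\sigma_x\chi(x)H(x)=O(\ell wL^3)$. Since $\chi(1-\chi)$ vanishes off $\Omega$, it follows from \eqref{e:P} that
\[
G(\chi)=\sum_{x\in Y}\sigma_x\chi(x)\big(P(x)-V^\circ(x)\big)=O(\ell wL^3).
\]
Moreover, for $x\in Y\cap B_{2\ell}$, the derivative of $G$ in $\eta_x$ at $\chi$ is $\sigma_x(2P(x)-V^\circ(x))=O(\ell L^2)$.

\emph{Step 2: neutrality.} By \eqref{e:green} and \eqref{e:L1}, we have $\sum_y\sigma_y\chi(y)=O(Lw)$. By \eqref{e:count}, each color occurs at least $cw^2$ times in $B_{\ell+w/2}\setminus B_\ell$. So we can make the sum vanish by decreasing $\chi$ at points of one color outside $B_\ell$, by a total of $O(Lw)$. This changes $G$ by
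\[
O\big(Lw\cdot\ell L^2+(Lw)^2L\big)=O(\ell wL^3).
\]

\emph{Step 3: rounding.} Suppose that two coordinates $\eta_x$ and $\eta_y$ lie in $(0,1)$. Replace them by $\eta_x+t\sigma_x$ and $\eta_y-t\sigma_y$. This preserves neutrality, and it changes $G$ by $\gamma t-2t^2\log|x-y|$ for some $\gamma\in\R$. We move $t$ in a direction with $\gamma t\ge0$ until one of the two coordinates reaches $0$ or $1$. Then $G$ decreases by at most $2\log(4\ell)$. Neutrality excludes having exactly one fractional coordinate. So after at most $Y(\Omega)$ steps we arrive at \eqref{e:eta}.

\emph{Step 4: conclusion.} Given $Y$, the probability of a coloring is proportional to the joint density. Our recoloring sends each good coloring with $X'\cap B_\ell\in\mathcal A$ to a coloring with $X\cap B_\ell\in\mathcal A$. It is at most $2^{C\ell w}$-to-one, because $\eta$ is prescribed off $\Omega$. Summing over colorings and averaging over $Y$ gives
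\[
\tfrac12-O(1/n)\le2^{C\ell w}e^{C\ell wL^3}\,\P(X\cap B_\ell\in\mathcal A).\qedhere
\]
\end{proof}

Together, the last two lemmas identify the intensities of large and small gaps with small relative error.

\begin{lemma}\label{l:univ}
The limit $q_\beta(r)$ exists and is positive for all $r\ge0$. There is also a constant $\kappa_\beta\in(0,\infty)$, depending only on $\beta$, such that the following holds. For every $K>0$, uniformly in $z_0\in B_*$ and $0\le r\le KL^{1/4}$,
\begin{equation}\label{e:univ}
\frac\pi{|\Sigma|}\E\,\#\{x\in X\cap\Sigma:d(x)>r\}=\big(1+O(L^{-1})\big)q_\beta(r),\qquad\frac1{|\Sigma|}\int_\Sigma\kappa=\big(1+O(L^{-1})\big)\kappa_\beta .
\end{equation}
\end{lemma}

\begin{proof}
Let $X'$ be as in Lemma~\ref{l:swap}. We use the same $L$, $\ell$, and $\Sigma$ for both gases. Take $J=\Sigma\cap\mathbb Z^2$, $\alpha_u=1$, and
\[
f_u=\#\{x\in X\cap T_u:d(x)>r\},\qquad\theta=2\exp\big(L^{4/5}-\beta r^4/8\big).
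\]
By \eqref{e:lambdabound} and \eqref{e:bulk}, Lemma~\ref{l:localize} applies to both gases. It produces the same function $F$ for both, and $F$ depends only on the configuration in $B_\ell$.

Let $\mathcal A=\{|F-\E F(X')|\le\theta\ell^{15/8}\}$. By \eqref{e:Fconc} for $X'$ and Lemma~\ref{l:swap}, we have $\P(X\cap B_\ell\in\mathcal A)\ge\exp(-C\ell^{3/2}L^3)$. On the other hand, \eqref{e:Fconc} for $X$ gives
\[
\P\big(|F(X)-\E F(X)|\ge\theta\ell^{15/8}\big)\le2\exp(-c\ell^{7/4}L^{-25}),
\]
which is smaller. So some configuration is within $\theta\ell^{15/8}$ of both means, and
\[
|\E F(X)-\E F(X')|\le2\theta\ell^{15/8}.
\]
For each gas, Lemma~\ref{l:localize} gives $\E F=(1+O(L^{-1}))\sum_u\E f_u+O(n^{-A})$ for every $A$. Further, \eqref{e:hole}, \eqref{e:irregular}, and \eqref{e:count} give $\sum_u\E f_u\ge\theta\ell^2e^{-2L^{4/5}}$. Since $\ell^{-1/8}=e^{-L/160}$, we conclude that
\begin{equation}\label{e:compare}
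\sum_{u\in J}\E f_u(X)=\big(1+O(L^{-1})\big)\sum_{u\in J}\E f_u(X').
\end{equation}

For the quadratic potential, changing $z_0'$ only translates $X'$. Integrating \eqref{e:compare} over the two disks $|z_0'|<1/2\pm\ell/\sqrt{n'}$ therefore bounds $q_{\beta,n'}(r)$ from above and below. This shows that the first quantity in \eqref{e:univ} equals $(1+O(L^{-1}))q_{\beta,n'}(r)$ for all $n'\in[n,n^2]$. In particular,
\[
q_{\beta,n'}(r)/q_{\beta,n}(r)=1+O(1/\log n),\qquad n\le n'\le n^2,\quad r\le K(\log n)^{1/4}.
\]
We apply this along the sequence $n,n^2,n^4,\dots$. The errors form a geometric series, so the same estimate holds for all $n'\ge n$. Hence $\log q_{\beta,n}(r)$ is a Cauchy sequence, and the claims about $q_\beta$ follow. We have also shown that
\begin{equation}\label{e:qrate}
q_{\beta,n}(r)=\big(1+O(L^{-1})\big)q_\beta(r),\qquad0\le r\le KL^{1/4}.
\end{equation}

For $\kappa$, let $f_u$ be the number of pairs counted in \eqref{e:pairbound}, with $\epsilon=1/n$, and let $\theta=L^5\epsilon^{2+\beta}$. By Lemma~\ref{l:pairs} and \eqref{e:count}, Lemma~\ref{l:localize} applies to both gases, and each of them satisfies
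\[
\sum_{u\in J}\E f_u=\big(1+O(L^{-1})\big)\frac{2\pi\epsilon^{2+\beta}}{2+\beta}\int_\Sigma\kappa\ge c\,\theta\ell^2L^{-9}.
\]
So \eqref{e:compare} holds again. By \eqref{e:rho2}, we have $\kappa(x)=\lim_{y\to0}|y|^{-\beta}\rho^{(2)}(x,x+y)$, so $\kappa$ does not depend on $L$ or on the lattice. We may therefore repeat the previous paragraph, with $q_{\beta,n}(r)$ replaced by the average of $\kappa$ over $B_{\sqrt n/2}$ for the quadratic gas centered at $0$.
\end{proof}

\section{Proofs of Main Results}

We use the following form of the Chen--Stein method.

\begin{lemma}\label{l:poisson}
In the setting of Lemma~\ref{l:localize}, suppose that $\theta=n^{-3/4}$ and that the $f_u$ are integer-valued. Let $Y=\sum_{u\in J}f_u$. Suppose that $\E Y=O(1)$ and
\begin{equation}\label{e:b2}
\sum_{u\in J}\E\Big[f_u\,\one\Big\{\sum_{u'\in J:\,|u'-u|\le2L}f_{u'}\ge2\Big\}\Big]\to0 .
\end{equation}
Then the total variation distance between the law of $Y$ and the Poisson law with mean $\E Y$ tends to zero.
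\end{lemma}

\begin{proof}
By \cite[Chapter 1]{BHJ}, this distance is at most the supremum of $|\E[Y\varphi(Y)]-\E Y\,\E\varphi(Y+1)|$ over all functions $\varphi$ with $|\varphi|\le1$. Let $Y_u=\sum_{|u'-u|>2L}f_{u'}$, which is a function of $X\setminus D_u$. By \eqref{e:b2}, uniformly in $\varphi$,
\[
\E[Y\varphi(Y)]=\sum_u\E[f_u\varphi(Y_u+1)]+o(1)=\sum_u\E[\lambda_u\varphi(Y_u+1)]+o(1).
\]
Lemma~\ref{l:localize} gives $\sum_u\E|F_u-\lambda_u|=o(1)$, so we may replace $\lambda_u$ by $F_u$. We then replace $Y_u$ by $Y$, which costs at most
\[
2\theta\sum_u\E[Y-Y_u]\le C\theta L^2\,\E Y=o(1).
\]
Thus $\E[Y\varphi(Y)]=\E[F\varphi(Y+1)]+o(1)$. Finally, $\E F=\E Y+o(1)$. Since $\#J\le Cn$, \eqref{e:Fconc} gives $\E|F-\E F|\le C\theta n^{1/2}L^{13}=o(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:large}]
The existence and positivity of $q_\beta$ were shown in Lemma~\ref{l:univ}. Given a large $r$, take $n=\lceil e^{r^4}\rceil$ and $Q(z)=|z|^2$, so that $a=1$ in the bulk and $s=O(\log r)$. By \eqref{e:campbell}, the function $q_{\beta,n}$ is the integral of the functions $p_x$ against a measure on pairs $(x,\omega)$. By \eqref{e:count}, the mass of this measure lies in $[c,C]$. By \eqref{e:irregular}, the irregular pairs are negligible when $A$ is large. Now \eqref{e:q} follows from \eqref{e:hole}, \eqref{e:hazard}, and \eqref{e:qrate}. This proves (a).

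The definition of $r_n$ and \eqref{e:q} give $nq_\beta(r_n)\to1$, and then
\begin{equation}\label{e:level}
nq_\beta\big((r_n^4+8t/\beta)^{1/4}\big)\to e^{-t},\qquad t\in\R .
\end{equation}

We turn to (b). By a \emph{threshold} we mean an $L$-Lipschitz function $r\colon B_*\to(0,\infty)$, depending on $n$, such that $7L/\beta\le r^4\le CL$ on $\overline B$. Let $E$ be the intersection of $B$ with a rectangle. We claim that every threshold satisfies
\begin{equation}\label{e:mean}
\E\,\#\{i:z_i\in E,\ g_i>r(z_i)\}=(1+o(1))\,n\int_Eq_\beta(r(z))\,\mu(\d z)+o(1).
\end{equation}
Let $z_0$ be within distance $n^{-2/5}$ of $E$, and set $\Sigma(z_0)=z_0+(\pi n\rho(z_0))^{-1/2}\Sigma$. Consider the gas centered at $z_0$. For $z_i\in\Sigma(z_0)$, the condition $g_i>r(z_i)$ lies between the two conditions $d(x_i)>r(z_0)\pm n^{-1/3}$. So \eqref{e:univ} and \eqref{e:q} give, uniformly in $z_0$,
\[
|\Sigma(z_0)|^{-1}\,\E\,\#\{i:z_i\in\Sigma(z_0),\ g_i>r(z_i)\}=(1+o(1))\,n\rho(z_0)\,q_\beta(r(z_0)).
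\]
By the continuity of $\rho$, we have $\int_{B_*}\one\{z\in\Sigma(z_0)\}|\Sigma(z_0)|^{-1}\d z_0=1+o(1)$ uniformly for $z\in E$. We integrate the last display over $z_0$ in $E$, once with the $n^{-2/5}$-neighborhood of $\partial E$ added and once with it removed. This bounds the left side of \eqref{e:mean} from above and below. The neighborhood contributes at most $n^{1-7/8-2/5+o(1)}=o(1)$, which proves \eqref{e:mean}.

Now let $r$ be a threshold with $n\int_Bq_\beta(r(z))\mu(\d z)=O(1)$. Consider a finite union of sets of the form
\[
\{(z,g):z\in E,\ r'(z)<g\le r''(z)\},
\]
where $E$ is as above, $r'\ge r$ is a threshold, and $r''$ is a threshold or $\infty$. Let $Y$ be the number of indices $i$ such that $(z_i,g_i)$ lies in this union. Center the gas at any point of $B$, and write $Y=\sum_uf_u$, where $f_u$ counts the particles that lie in $T_u$. Each $f_u$ is a function of $X\cap B_L(u)$.

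We check the hypotheses of Lemma~\ref{l:poisson}, with $\alpha_u=a(u)$. By \eqref{e:mean}, $\E Y=O(1)$. By \eqref{e:lambdabound}, $\lambda_u\le n^{-7/8+o(1)}$ with overwhelming probability. A particle $x$ contributes to \eqref{e:b2} only if its unfolded gap exceeds $r$, and some other particle $y$ within distance $2L+3$ has $d(y)>L^{1/5}$. We apply \eqref{e:campbell}, \eqref{e:irregular}, and \eqref{e:nocluster} with $R=10L$. They bound the sum in \eqref{e:b2} by
\[
2L^{-10}\,\E\,\#\{i:z_i\in B,\ g_i>r(z_i)\}+o(1)=o(1).
\]
Lemma~\ref{l:poisson} therefore gives
\begin{equation}\label{e:TV}
d_{\mathrm{TV}}\big(Y,\operatorname{Poisson}(\E Y)\big)\to0 .
\end{equation}

Finally, take the constant thresholds $(r_n^4+8t/\beta)^{1/4}$. By \eqref{e:level}, \eqref{e:mean}, and \eqref{e:TV}, the mean and the void probability of the process in (b) converge to those of the claimed limit, on every finite union of relatively compact half-open boxes. Since the limit is a simple point process, this implies convergence in distribution, by Kallenberg's criterion \cite[Chapter 4]{Kal}.
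\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:max}]
Let $\Phi(r)=\int_Bq_\beta(r\sqrt{\pi\rho})\,\d\mu$ and $\gamma=\beta(\pi\rho_*)^2/8$. Since $B$ is open, the set $B\cap\{\rho<\rho_*+\epsilon\}$ has positive measure for every $\epsilon>0$. By the first estimate in \eqref{e:q}, this set carries a fraction $1-o(1)$ of $\Phi(r)$ as $r\to\infty$, and $\log\Phi(r)\sim-\gamma r^4$. Hence $\bar r_n^4\sim\gamma^{-1}\log n$. The second estimate in \eqref{e:q} then gives
\[
\Phi\big((r^4+t/\gamma)^{1/4}\big)/\Phi(r)\to e^{-t},\qquad t\in\R.
\]
Since $\Phi$ is monotone, it follows that $n\Phi(\bar r_n)\to1$.

The function $r(z)=(\bar r_n^4+t/\gamma)^{1/4}\sqrt{\pi\rho(z)}$ is a threshold. By \eqref{e:mean} and \eqref{e:TV}, the number of indices $i$ with $z_i\in B$ and $n^2d_i^4>\bar r_n^4+t/\gamma$ converges in distribution to a Poisson variable with mean $e^{-t}$. The event in the corollary says that this number is less than $k$.
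\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:small}]
Set $c_\beta=\pi^2\kappa_\beta/(2+\beta)$. Fix $t>0$ and let $\epsilon=(1+o(1))\,tn^{-1/(2+\beta)}$. Integrating \eqref{e:rho2} over a half-disk and using \eqref{e:univ}, we obtain
\[
\E\,\#\{(x,y)\in X^2:x\in\Sigma,\ \Re x<\Re y,\ |x-y|\le\epsilon\}=(1+o(1))\frac{|\Sigma|}{\pi n}\,c_\beta t^{2+\beta}.
\]
We average over $z_0$ as in the proof of \eqref{e:mean}. This shows that the expected number of points of the process in $E\times[0,t]$ tends to $c_\beta t^{2+\beta}\mu(E)$, whenever $E$ is the intersection of $B$ with a rectangle.

Let $Y$ be the number of points of the process in a finite union of bounded boxes. Write $Y=\sum_uf_u$, where $f_u$ counts the pairs whose left point lies in $T_u$. Every counted pair has microscopic distance at most $\epsilon'=Cn^{-1/(2+\beta)}$. By \eqref{e:pairbound} and \eqref{e:count}, we have $\lambda_u\le L^5/n$ with overwhelming probability.

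To check \eqref{e:b2}, we condition on $X\setminus B_{10L}(u)$ and on the positions of the two particles of a pair counted by $f_u$. By \eqref{e:count}, we may assume that $X(B_{10L}(u))\le L^3$. A second counted pair nearby requires one of the remaining particles to lie in $B_{3L}(u)$ and within distance $\epsilon'$ of another particle. By \eqref{e:wegner}, this has conditional probability at most $CL^6\epsilon'^2=o(1)$. Since $\E Y=O(1)$, \eqref{e:b2} follows. Lemma~\ref{l:poisson} and Kallenberg's criterion now give the convergence of the process.

By \eqref{e:rho2}, the expected number of pairs at microscopic distance $O(\epsilon')$ with exactly one point in $B$ tends to zero. So the limit in \eqref{e:min} is the probability that the limiting process has no point in $\{(z,t'):t'\le t\sqrt{\pi\rho(z)}\}$. This probability is the right side of \eqref{e:min}.
\end{proof}

\end{document}
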